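\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\alg}{Alg}
\DeclareMathOperator{\comm}{Comm}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RN}{\mathbb{R}^{\mathbb{N}}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}

\title{Maximal amenable subalgebras in semicircular systems:\\ Free complements, Rigidity, Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

Each variable of a semicircular system generates a maximal abelian, and even maximal amenable, subalgebra of the free group factor. Popa's free complementation problem asks for a converse: is every maximal amenable subalgebra of a free group factor one side of a free product decomposition?

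Our first result is that the answer is no. Every diffuse amenable tracial von Neumann algebra with separable predual embeds in the free group factor as a maximal amenable subalgebra with no free complement. The second result is a new invariant of abelian subalgebras. It yields a maximal amenable abelian subalgebra which is fixed pointwise by every automorphism that preserves it. The third result is that maximal amenable abelian subalgebras of the free group factor cannot be classified, up to automorphism, by countable structures.

\subsection*{Keywords:}
Semicircular systems, free group factors, maximal amenable subalgebras, free complementation, amalgamated free products, mutually unbiased bases, turbulence.

\section*{Introduction}

\subsection*{Summary of results}

We prove three theorems about the von Neumann algebra $\fA_n$ generated by a semicircular system $s_1,\ldots,s_n$, where $2\le n\le\infty$. The first solves the free complementation problem. The second computes an invariant which tells maximal amenable abelian subalgebras apart. The third shows that there are too many of these subalgebras to classify.

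All three are proved for $n=\infty$. They pass to finite $n$ by the recent isomorphism of the free group factors \cite{OAI26,Shl26}, which is used for nothing else.

\subsection*{Free complements}

The algebra $\fA_n$ is the factor of the free group on $n$ generators \cite{VDN92}. Write $\alg(y)$ for the von Neumann algebra generated by $y$, and $\comm(y)$ for the commutant of $y$ in $\fA_n$. The third part of Langer's thesis \cite{Lan13} gives an elementary proof, by means of an explicit projection formula, that:
\[ \alg(s_i)=\comm(s_i). \]
Popa \cite{Pop83a} had shown that $\alg(s_i)$ is even maximal among the \emph{amenable} subalgebras. By Connes' theorem \cite{Con76} these are the subalgebras generated by an increasing sequence of finite dimensional algebras.

Both arguments rest on the presence of the other generators. A subalgebra $Q\subseteq M$ is \emph{freely complemented} if $M=Q*N$ for some subalgebra $N$. A diffuse amenable subalgebra which is freely complemented is always maximal amenable. Popa's \emph{free complementation problem} (see \cite{Pop21,BDH24}) asks whether every maximal amenable subalgebra of $\fA_n$ arises in this way.

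There was good evidence for a positive answer. It would imply the Peterson--Thom conjecture, that a diffuse amenable subalgebra of $\fA_n$ lies in only one maximal amenable subalgebra. This conjecture is true, by work of Hayes \cite{Hay22} combined with that of Belinschi and Capitaine \cite{BeC22} or of Bordenave and Collins \cite{BoC23}. A positive answer would also imply that the orthogonal complement of a maximal amenable subalgebra embeds in a multiple of its coarse bimodule, and this too is true \cite{HJK25}. Boschert, Davis and Hiatt \cite{BDH24} found free complements for a large class of abelian subalgebras. Nevertheless we have:

\begin{main}\label{thm:fc}
Let $Q$ be a diffuse amenable tracial von Neumann algebra with separable predual. There is a trace preserving embedding $Q\subseteq\fA_n$ such that $Q$ is maximal amenable and is not freely complemented. It is not freely complemented in any tracial von Neumann algebra containing $\fA_n$ either.
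\end{main}

For example, there is a standard semicircular element $y\in\fA_n$ for which $\alg(y)=\comm(y)$ is maximal amenable, but which belongs to no semicircular system generating $\fA_n$. We know of no earlier counterexample to the problem, for any $Q$.

\subsection*{Rigid projections}

A \emph{deformation} of a tracial von Neumann algebra $M$ is a sequence of unital, trace preserving, completely positive maps $\Phi_r:M\to M$ such that $\|\Phi_r(x)-x\|_2\to0$ for every $x\in M$. If $A\subseteq M$ is abelian, there is a largest projection $e\in A$ for which this convergence is uniform on the unit ball of $Ae$. We call it the \emph{rigid projection} of the deformation, and define:
\[ \mathcal R(A\subseteq M)=\{\text{rigid projections of deformations of } M\}. \]
When $A$ is diffuse and freely complemented, this set contains every projection of $A$ (Proposition \ref{prop:tame}).

Let $A=L^\infty[0,1]$ with Lebesgue measure. Let $D_m\subseteq A$ consist of the functions which are constant on each interval $[i3^{-m},(i+1)3^{-m})$. We say that a von Neumann subalgebra $Z\subseteq A$ is \emph{triadic} if it is generated by the algebras $Z\cap D_m$.

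\begin{main}\label{thm:rigid}
For every diffuse triadic subalgebra $Z\subseteq A$ there is an embedding of $A$ as a maximal amenable subalgebra of $\fA_n$ such that:
\[ \boxed{\mathcal R(A\subseteq\fA_n)=\{\text{projections of } Z\}} \]
For a suitable choice of $Z$, every automorphism $\theta$ of $\fA_n$ with $\theta(A)=A$ fixes $A$ pointwise.
\end{main}

For example, let $Z$ consist of the functions of period $1/3$. A deformation which converges uniformly on the first third of $A$ must then converge uniformly on all of $A$. This already rules out a free complement. The last statement of the theorem should be compared with the case of $\alg(s_i)$, all of whose trace preserving automorphisms extend to $\fA_n$.

\subsection*{Classification}

Two subalgebras of $\fA_n$ are \emph{conjugate} if an automorphism of $\fA_n$ carries one onto the other.

\begin{main}\label{thm:class}
The maximal amenable abelian subalgebras of $\fA_n$ form continuum many conjugacy classes, and they are not classifiable by countable structures.

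More precisely, there is no Borel map $f$, from the unit ball of $\fA_n$ with the metric $\|\cdot\|_2$ to the countable structures of a countable language, with the following property: for self-adjoint $y,y'$ which generate maximal amenable subalgebras, $f(y)\cong f(y')$ if and only if $\alg(y)$ and $\alg(y')$ are conjugate.
\end{main}

\subsection*{Outline}

Section \ref{sec:background} collects the known results that we need. In Section \ref{sec:rays} we build $\fA_\infty$ by gluing along an infinite ray of finite dimensional algebras. The algebra sitting at the end of the ray is maximal amenable whenever it is diffuse and amenable.

In Section \ref{sec:twisted} we choose a ray along which information travels with a summable loss. A map which is close to the identity at one step of the ray, and on the algebra at the end, is then close to the identity at all later steps. In Section \ref{sec:rigid} we deduce Theorem \ref{thm:rigid}. A reader who wants only one counterexample may stop there. Theorem \ref{thm:class} is proved in Section \ref{sec:class}, and Theorem \ref{thm:fc} in Section \ref{sec:general}.

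Several ideas are borrowed. Rays of finite groups which are generated by a finite set together with a locally finite subgroup at the end appear in Dunwoody's inaccessible group \cite{Dun93}. Boutonnet and Carderi \cite{BCa15} obtained maximal amenable subalgebras from stabilizers of boundary points. Building abelian subalgebras by repeatedly twisting matrix algebras goes back to Tauer \cite{Tau65}, and our twists come from orthogonal subalgebras \cite{Pop83b,WF89}. Uniform convergence of deformations, and the separability argument of Section \ref{sec:class}, are methods of Popa \cite{Pop06}. Turbulence was brought to von Neumann algebras by Sasyk and T\"ornquist \cite{ST09}.

\section{Tracial von Neumann algebras}\label{sec:background}

\subsection{Notation}

Every von Neumann algebra has separable predual and comes with a faithful normal tracial state $\tau$. We put $\|x\|_2=\tau(x^*x)^{1/2}$. Inclusions are unital and preserve the trace, and $E_B$ is the trace preserving conditional expectation onto $B$. An algebra is \emph{diffuse} if it has no minimal projection. The minimal projections of an abelian algebra are called its \emph{atoms}.

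\subsection{Amalgamated free products}

We use two standard consequences of the decomposition of an amalgamated free product into reduced words \cite{VDN92}.
\begin{itemize}
\item[(F1)] If $M=M'*_KM''$ and $K\subseteq B\subseteq M''$, then the expectation onto the algebra generated by $M'$ and $B$ restricts to $E_B$ on $M''$.
\item[(F2)] If $K\subseteq B\subseteq N$, then $(P*_KB)*_BN=P*_KN$. Hence, if $K$ and $K'$ are subalgebras of $B$, then $(P*_KB)*_{K'}P'=P*_K(B*_{K'}P')$.
\end{itemize}

\subsection{Three known theorems}

\begin{theorem}[Dykema \cite{Dyk93}]\label{dykema}
If $F$ is finite dimensional, then $F*\fA_\infty\cong\fA_\infty$.
\end{theorem}

\begin{theorem}[Boutonnet and Houdayer \cite{BH18}]\label{absorption}
Let $M=M'*_KM''$ with $K$ finite dimensional. If $P\subseteq M$ is amenable and $P\cap M''$ is diffuse, then $P\subseteq M''$.
\end{theorem}

This is a special case of the main theorem of \cite{BH18}, since no corner of a diffuse algebra embeds in a finite dimensional one.

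\begin{theorem}[OpenAI \cite{OAI26}, see also Shlyakhtenko \cite{Shl26}]\label{iso}
For every $n\ge2$ we have $\fA_n\cong\fA_\infty$.
\end{theorem}

In view of Theorem \ref{iso} we take $n=\infty$ from now on.

\subsection{Bimodules}

A \emph{bimodule} over $M$ is a Hilbert space $\cH$ with commuting normal left and right actions of $M$. A vector $\eta$ is \emph{$B$-central} if $b\eta=\eta b$ for all $b\in B$. We write $P_B$ for the orthogonal projection onto the $B$-central vectors. Note that $B\subseteq B'$ implies $P_{B'}\le P_B$. The vector $P_B\eta$ lies in the closed convex hull of the vectors $u\eta u^*$, where $u$ runs over the unitaries of $B$. If $B$ is finite dimensional, it is their average for Haar measure.

Every bimodule over the matrix algebra $\Mat_d$ is a direct sum of copies of $L^2(\Mat_d)$.

To a unital, trace preserving, completely positive map $\Phi:M\to M$ one associates a bimodule $\cH$ and a unit vector $\xi$ with $\langle x\xi y,\xi\rangle=\tau(\Phi(x)y)$, see \cite{Pop06}. We have $\|x\xi\|=\|\xi x\|=\|x\|_2$ and $\|x\xi-\xi x\|^2=2\|x\|_2^2-2\operatorname{Re}\tau(\Phi(x)x^*)$. Since $\Phi$ contracts $\|\cdot\|_2$, this gives:
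\begin{equation}\label{eq:gns}
\|\Phi(x)-x\|_2^2\;\le\;\|x\xi-\xi x\|^2\;\le\;2\|x\|_2\,\|\Phi(x)-x\|_2 .
\end{equation}

\subsection{Rigid projections in a free product}

Let $(\Phi_r)$ be a deformation of $M$ and let $A\subseteq M$ be abelian. Consider the projections $e\in A$ for which the convergence is uniform on the unit ball of $Ae$. This family is closed under finite suprema. It is closed under increasing limits because $\|\Phi_r(a)-a\|_2\le2\|a\|_2$. It therefore has a largest element, so the rigid projection is well defined.

\begin{proposition}\label{prop:tame}
If $A$ is diffuse and abelian, and $A\subseteq M\subseteq A*N$, then every projection $e\in A$ belongs to $\mathcal R(A\subseteq M)$.
\begin{proof}
Choose increasing finite dimensional algebras $C_r$ which generate $A(1-e)$, and let $B_r=Ae\oplus C_r$. The maps $\Phi_r=E_M\circ E_{B_r*N}$ form a deformation of $M$. By (F1) they restrict to $E_{B_r}$ on $A$, so they fix $Ae$.

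Let $0\ne f\le1-e$ be a projection of $A$, and choose unitaries $v_l$ of $Af$ which tend weakly to zero. For fixed $r$ we have $E_{B_r}(v_l)\to0$, since $C_r$ is finite dimensional. Thus $\|\Phi_r(v_l)-v_l\|_2\to\|f\|_2$, and the convergence is not uniform on the unit ball of $Af$.
\end{proof}
\end{proposition}

\section{Rays}\label{sec:rays}

\subsection{Definition}

\begin{definition}
A \emph{ray} is a sequence of finite dimensional algebras and embeddings:
\[ K_1\subseteq L_1\supseteq K_2\subseteq L_2\supseteq K_3\subseteq\cdots \]
A \emph{thread} in the ray is a sequence of subalgebras $Q_k\subseteq K_k$ such that $Q_k\subseteq Q_{k+1}$ inside $L_k$.
\end{definition}

Given a ray, put $V_0=K_1*\fA_\infty$ and $V_k=L_k*\fA_\infty$ for $k\ge1$. Define:
\[ M_1=V_0,\qquad M_{k+1}=M_k*_{K_k}V_k . \]
The \emph{algebra of the ray} is the tracial inductive limit $M$ of the $M_k$. Let $T_k\subseteq M$ be generated by $V_k,V_{k+1},\ldots$ By (F2) we have:
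\begin{equation}\label{eq:split}
M=M_k*_{K_k}T_k\qquad\text{for all } k\ge1 .
\end{equation}
The \emph{end} of the ray is the algebra $T=\bigcap_kT_k$.

\begin{proposition}\label{prop:free}
The algebra of any ray is isomorphic to $\fA_\infty$.
\begin{proof}
By Theorem \ref{dykema} there is an isomorphism $V_k\cong K_k*\fA_\infty$. Two trace preserving embeddings of a finite dimensional algebra in a $\mathrm{II}_1$ factor are unitarily conjugate, so we may assume that it is the identity on $K_k$. Thus $V_k=K_k*W_k$ with $W_k\cong\fA_\infty$. By (F2) we get $M_{k+1}=M_k*W_k$, and so:
\[ M=M_1*W_1*W_2*\cdots\cong\fA_\infty . \qedhere \]
\end{proof}
\end{proposition}

\subsection{Maximal amenability}

For a thread $(Q_k)$ let us define:
\[ \delta_k=\sup\{\|E_{K_{k+1}}(y)\|_2 \;:\; y\in K_k,\ \|y\|\le1,\ E_{Q_k}(y)=0\}. \]
This number is computed inside the finite dimensional algebra $L_k$.

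\begin{proposition}\label{prop:maximal}
Let $Q\subseteq M$ be the algebra generated by a thread. If $Q$ is diffuse and $\delta_k\to0$, then $Q=T$, and $Q$ is maximal amenable in $M$.
\begin{proof}
The algebra $Q$ is amenable and lies in every $T_k$. By equation (\ref{eq:split}) and Theorem \ref{absorption}, an amenable subalgebra which contains $Q$ also lies in every $T_k$. It remains to show that $T\subseteq Q$.

Let $x\in T$ with $\|x\|\le1$ and $E_Q(x)=0$. Put $x_k=E_{M_k}(x)$, so that $\|x_k-x\|_2\to0$. By (F1) we have $x_k=E_{K_k}(x)\in K_k$, and hence $E_{Q_k}(x_k)=0$. Therefore:
\[ \|x_k\|_2^2=\langle x_{k+1},x_k\rangle=\langle x_{k+1},E_{K_{k+1}}(x_k)\rangle\le\delta_k . \]
It follows that $x=0$.
\end{proof}
\end{proposition}

\subsection{Transmission along a ray}

The next lemma will mostly be applied with $P_i=P_{K_i}$ and $P_i'=P_{L_i}$.

\begin{lemma}\label{lem:transmit}
Let $P_j,\ldots,P_k$ and $P'_j,\ldots,P'_k$ be orthogonal projections on a Hilbert space, with $P'_i\le P_{i+1}$ for $j\le i<k$. Suppose that $\|P_i\eta-P'_i\eta\|\le\lambda_i\|\eta\|$ for $j\le i\le k$. Then:
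\[ \boxed{\|P_j\eta-P'_jP'_{j+1}\cdots P'_k\,\eta\|\le(\lambda_j+\cdots+\lambda_k)\,\|\eta\|} \]
\begin{proof}
The vectors $P'_j\cdots P'_{i-1}P_i\eta$ and $P'_j\cdots P'_{i-1}P'_i\eta$ differ by at most $\lambda_i\|\eta\|$. For $i<k$ the second one is equal to $P'_j\cdots P'_iP_{i+1}\eta$. Now sum over $i$.
\end{proof}
\end{lemma}

\section{Twisted rays}\label{sec:twisted}

\subsection{Unbiased unitaries}

Two unitaries $u,u'\in\Mat_b$ are \emph{unbiased} if every entry of $u^*u'$ has modulus $b^{-1/2}$. Let $\Delta\subseteq\Mat_b$ be the diagonal algebra. If $u$ and $u'$ are unbiased, then for $d,d'\in\Delta$ we have $\tau(udu^*\,u'd'u'^*)=\tau(d)\tau(d')$. In other words, the traceless parts of $u\Delta u^*$ and $u'\Delta u'^*$ are orthogonal.

When $b$ is a power of $3$ there are $b$ pairwise unbiased unitaries \cite{WF89}. Indeed, let $\chi$ be a non-trivial additive character of the field with $b$ elements. For $\alpha,x,y$ in this field put:
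\[ u_\alpha(x,y)=b^{-1/2}\chi(\alpha x^2+xy). \]
For $\alpha\ne\beta$, each entry of $u_\alpha^*u_\beta$ is $b^{-1}$ times a quadratic Gauss sum, and such a sum has modulus $b^{1/2}$.

\subsection{Choice of scales}

Fix a diffuse triadic subalgebra $Z\subseteq A=L^\infty[0,1]$. The largest trace of an atom of $Z\cap D_m$ tends to zero. Otherwise some decreasing sequence of such atoms would converge to an atom of $Z$.

We may therefore choose, one after the other, integers $m_1<n_1<m_2<n_2<\cdots$ such that, with the notation:
\[ Z_k=Z\cap D_{m_k},\qquad A_k=D_{n_k},\qquad N_k=3^{n_k},\qquad b_k=N_{k+1}/N_k, \]
the following conditions hold:
\begin{itemize}
\item[(a)] $n_k\ge m_k+2k+5$;
\item[(b)] every atom of $Z_{k+1}$ has trace at most $1/(kN_k)$;
\item[(c)] $b_k\ge N_k$.
\end{itemize}
Number the atoms of $A_k$ from $1$ to $N_k$. The indices lying under one atom of $Z_k$ form a \emph{block}. By (a), the size of each block is a multiple of $3^{2k+5}$.

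\subsection{Definition}

Regard $A_k$ as the diagonal of $\Mat_{N_k}$. Write $\Mat_{N_{k+1}}=\Mat_{N_k}\otimes\Mat_{b_k}$, so that $A_{k+1}=A_k\otimes\Delta$. Define:
\[ K_k=Z_k'\cap\Mat_{N_k},\qquad L_k=Z_k'\cap\Mat_{N_{k+1}}=K_k\otimes\Mat_{b_k}. \]
Each of these algebras is a direct sum of matrix algebras, one for each block, and has center $Z_k$. Since $Z_k\subseteq Z_{k+1}$, there is a natural inclusion $K_{k+1}\subseteq L_k$. It is the other embedding which we twist.

\begin{definition}
A \emph{twist} at level $k$ is a unitary $w=\sum_ie_{ii}\otimes w_i\in L_k$ such that the unitaries $w_i\in\Mat_{b_k}$ are pairwise unbiased, once at most one exceptional index has been removed. Given a twist at each level, the \emph{twisted ray} is obtained by embedding $K_k$ in $L_k$ as follows:
\begin{equation}\label{eq:twist}
y\longmapsto w^*(y\otimes1)w=\sum_{i,j}y_{ij}\,e_{ij}\otimes w_i^*w_j .
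\end{equation}
\end{definition}

Twists exist by (c). The exceptional index will be needed only in Section \ref{sec:class}. On $A_k$ the map (\ref{eq:twist}) is the usual inclusion $A_k\subseteq A_{k+1}$. Thus $(A_k)$ is a thread, and it generates a copy of $A$ in the algebra $M\cong\fA_\infty$ of the ray.

\subsection{Two key lemmas}

\begin{lemma}\label{lem:maximal}
The algebra $A$ is maximal amenable in $M$.
\begin{proof}
By Proposition \ref{prop:maximal} it is enough to show that $\delta_k\to0$. Let $y\in K_k$ be a contraction with zero diagonal. Let $y'$ be obtained from $y$ by replacing the exceptional row and column with zeros. Then $\|y-y'\|_2\le2N_k^{-1/2}$.

In the image of $y'$ under (\ref{eq:twist}), the entries of the submatrix $y'_{ij}w_i^*w_j$ all have the same modulus. The expectation $E_{K_{k+1}}$ keeps an entry if its row and its column lie under the same atom of $Z_{k+1}$, and erases it otherwise. By (b), at most $N_{k+1}/(kN_k)=b_k/k$ entries are kept in each row. Hence $\|E_{K_{k+1}}(y')\|_2^2\le\|y'\|_2^2/k$, and:
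\[ \delta_k\le k^{-1/2}+2N_k^{-1/2}. \qedhere \]
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:gap}
If $\eta$ is an $A_{k+1}$-central vector in a bimodule $\cH$ over $L_k$, then:
\[ \|P_{K_k}\eta-P_{L_k}\eta\|\le3^{-k-2}\|\eta\| . \]
\begin{proof}
We must bound the norm of $(P_{K_k}-P_{L_k})P_{A_{k+1}}$. The ranges of the three projections lie in the sum of the spaces $z\cH z$, over the atoms $z$ of $Z_k$, and each of these spaces is invariant under all three. Now $z\cH z$ is a bimodule over $zL_k=\Mat_a\otimes\Mat_{b_k}$, where $a$ is the size of the block. We may therefore assume that $\cH=L^2(\Mat_a\otimes\Mat_{b_k})$.

After conjugating by $w$, the algebra $zK_k$ becomes $\Mat_a\otimes1$, and $\eta$ takes the form:
\[ \eta=\sum_ie_{ii}\otimes d_i,\qquad d_i\in w_i\Delta w_i^*,\qquad\|\eta\|^2=\frac1a\sum_i\|d_i\|_2^2 . \]
Put $d_i^\circ=d_i-\tau(d_i)$. Then:
\[ P_{K_k}\eta-P_{L_k}\eta=1\otimes\frac1a\sum_id_i^\circ . \]
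With at most one exception the $d_i^\circ$ are pairwise orthogonal, so $\|\sum_id_i^\circ\|_2^2\le2\sum_i\|d_i\|_2^2$. The square of the required norm is thus at most $2/a$, which is less than $3^{-2k-4}$.
\end{proof}
\end{lemma}

We shall write $\Lambda_j=\sum_{k\ge j}3^{-k-2}$. Note that $\Lambda_1=1/18$.

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Throughout this section $M$ is the algebra of a twisted ray for $Z$.

\subsection{Every rigid projection lies in $Z$}

\begin{proposition}\label{prop:spread}
The rigid projection $e\in A$ of any deformation $(\Phi_r)$ of $M$ belongs to $Z$.
\begin{proof}
Fix $c>0$, and let $g\in Z$ be the spectral projection of $E_Z(e)$ for the interval $[c,1]$. We shall prove that $g\le e$. As $c$ decreases to zero, $g$ increases to the support of $E_Z(e)$, which dominates $e$. It will follow that $e$ is equal to this support, and so lies in $Z$.

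Let $d=e\,g\,E_Z(e)^{-1}$. This is a positive bounded element of $Ae$, and $E_Z(d)=g$. Let $(\cH,\xi)$ be the bimodule and the vector associated with $\Phi_r$, where we leave the dependence on $r$ out of the notation. Define:
\[ \eta=P_A(d\xi),\qquad\sigma=\|\eta-d\xi\|,\qquad\zeta_k=P_{L_k}\eta . \]
We shall show that the $L_k$-central vector $\zeta_k$ is close to $g\xi$ for all large $k$.

\medskip\noindent\emph{Step 1: $\sigma\to0$ as $r\to\infty$.}
For every unitary $v\in A$ we have:
\[ \|vd\xi-d\xi v\|\le\|vd\,\xi-\xi\,vd\|+\|\xi d-d\xi\| . \]
Both $vd$ and $d$ lie in $Ae$ and have norm at most $1/c$. By equation (\ref{eq:gns}), the right hand side tends to zero uniformly in $v$. Since $\eta$ lies in the closed convex hull of the vectors $vd\xi v^*$, we get $\sigma\to0$.

\medskip\noindent\emph{Step 2: the norm of $\zeta_k$.}
Put $d_k=E_{A_{k+1}}(d)\in L_k$ and $\zeta=P_{L_k}(d_k\xi)$. The functional $x\mapsto\langle x\zeta,\zeta\rangle$ on $L_k$ is invariant under unitary conjugation, so it factors through the expectation onto the center $Z_k$. Since $E_{Z_k}(d_k)=E_{Z_k}(g)\le1$, the Cauchy--Schwarz inequality gives:
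\[ \|\zeta\|^2=\langle d_k\xi,\zeta\rangle\le\langle d_k\xi,\xi\rangle^{1/2}\langle d_k\zeta,\zeta\rangle^{1/2}\le\tau(g)^{1/2}\|\zeta\| . \]
Moreover $\|d_k\xi-d\xi\|=\|d_k-d\|_2\to0$. Therefore:
\begin{equation}\label{eq:norm}
\limsup_{k\to\infty}\|\zeta_k\|\le\tau(g)^{1/2}+\sigma .
\end{equation}

\medskip\noindent\emph{Step 3: the inner product of $\zeta_k$ with $g\xi$.}
Let $j\le k$. Both $\eta$ and $\zeta_k$ are $A_{k+1}$-central and have norm at most $\|d\|_2$. They have the same image under $P_{L_j}\cdots P_{L_k}$. By Lemmas \ref{lem:gap} and \ref{lem:transmit} we have:
\[ \|P_{K_j}(\zeta_k-\eta)\|\le2\Lambda_j\|d\|_2 . \]
The vector $E_{Z_j}(g)\,P_{K_j}\xi$ is $K_j$-central, and so:
\[ \|g\xi-P_{K_j}(g\xi)\|\le\|g-E_{Z_j}(g)\|_2+\|\xi-P_{K_j}\xi\| . \]
Since $\|\zeta_k-\eta\|\le\|\eta\|\le\|d\|_2$, these two estimates give $|\langle\zeta_k-\eta,g\xi\rangle|\le\varepsilon_j$, where:
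\[ \varepsilon_j=\|d\|_2\bigl(2\Lambda_j+\|g-E_{Z_j}(g)\|_2+\|\xi-P_{K_j}\xi\|\bigr). \]
Finally $\langle d\xi,g\xi\rangle=\tau(gd)=\tau(g)$. Therefore:
\begin{equation}\label{eq:inner}
\operatorname{Re}\langle\zeta_k,g\xi\rangle\ge\tau(g)-\sigma-\varepsilon_j\qquad\text{for all } k\ge j .
\end{equation}

\medskip\noindent\emph{Step 4: uniform convergence.}
Put $\beta=\limsup_k\|\zeta_k-g\xi\|$. By equations (\ref{eq:norm}) and (\ref{eq:inner}), for every $j$ we have:
\[ \beta^2\le\sigma^2+4\sigma+2\varepsilon_j . \]
Since $K_j$ is finite dimensional, equation (\ref{eq:gns}) shows that $\|\xi-P_{K_j}\xi\|\to0$ as $r\to\infty$. Letting first $r$ and then $j$ tend to infinity, we see that $\beta\to0$ as $r\to\infty$.

A contraction $a\in A_l$ commutes with $\zeta_k$ for all $k\ge l$, so $\|ag\xi-g\xi a\|\le2\beta$. By approximation in $\|\cdot\|_2$, the same bound holds for every contraction of $A$. If $a$ is a contraction in $Ag$ we obtain:
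\[ \|\Phi_r(a)-a\|_2\le\|ag\xi-\xi ga\|\le2\beta+\|g\xi-\xi g\| . \]
The right hand side does not depend on $a$, and tends to zero. Hence $g\le e$.
\end{proof}
\end{proposition}

\subsection{Every projection of $Z$ occurs}

\begin{proposition}\label{prop:occur}
Every projection $p\in Z$ belongs to $\mathcal R(A\subseteq M)$.
\begin{proof}
Choose projections $p_r\in Z_r$ with $\|p_r-p\|_2\to0$. Let $S_r\subseteq T_r$ be generated by $L_r,L_{r+1},\ldots$ This algebra contains $A$, and $p_r$ lies in its center. Thus $B_r=S_rp_r\oplus K_r(1-p_r)$ is a subalgebra of $T_r$ which contains $K_r$.

Let $\Phi_r$ be the expectation onto the algebra generated by $M_r$ and $B_r$. These maps form a deformation, because $\Phi_r$ fixes $M_r$. By (F1) we have:
\[ \Phi_r(a)-a=(E_{K_r}(a)-a)(1-p_r)\qquad\text{for all } a\in A . \]
If $a$ is a contraction in $Ap$, then $\|\Phi_r(a)-a\|_2\le2\|a(1-p_r)\|_2\le2\|p-p_r\|_2$.

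Now let $0\ne f\le1-p$ be a projection of $A$, and let $v_l$ be unitaries of $Af$ which tend weakly to zero. Then $\lim_l\|\Phi_r(v_l)-v_l\|_2=\|f(1-p_r)\|_2$, and this tends to $\|f\|_2>0$ as $r\to\infty$. So the rigid projection is exactly $p$.
\end{proof}
\end{proposition}

Together with Proposition \ref{prop:free} and Lemma \ref{lem:maximal}, these two propositions prove the first statement of Theorem \ref{thm:rigid}.

\subsection{A subalgebra with no symmetry}\label{sec:nosym}

Make the change of variable $t=x^2$, so that $A=L^\infty([0,1],2x\,dx)$. Define:
\[ Z=\{a\in A \;:\; a(x)=a(1-x)\}. \]
This algebra is diffuse. It is generated by the indicator functions of the sets $[\alpha,1-\alpha]$, where $\alpha<1/2$ is a triadic rational. The square of a triadic rational is a triadic rational, so $Z$ is triadic.

\begin{proposition}\label{prop:nosym}
Let $M$ and $M'$ be the algebras of two twisted rays for this $Z$. Every isomorphism $\theta:M\to M'$ with $\theta(A)=A$ is the identity on $A$.
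\begin{proof}
An isomorphism of factors preserves the trace, and so carries deformations to deformations. By Propositions \ref{prop:spread} and \ref{prop:occur} we have $\theta(Z)=Z$. Hence $\theta$ commutes with the expectation $E_Z:A\to Z$, which is given by:
\[ E_Z(a)(x)=x\,a(x)+(1-x)\,a(1-x). \]
The coordinate function $x$ is the largest $h\in A$ such that $E_Z(a)\ge ha$ for all $a\ge0$. To see that it is the largest, take $a$ to be the indicator function of either half of the interval. Therefore $\theta(x)=x$. Since $x$ generates $A$, the proof is complete.
\end{proof}
\end{proposition}

The case $M=M'$ is the second statement of Theorem \ref{thm:rigid}.

\section{Proof of Theorem \ref{thm:class}}\label{sec:class}

\subsection{A family of twists}

We keep the subalgebra $Z$ of Section \ref{sec:nosym}, and we fix the scales $m_k,n_k$. At level $k$, choose pairwise unbiased unitaries $u_1,\ldots,u_{N_k}\in\Mat_{b_k}$ and a permutation matrix $\pi\in\Mat_{b_k}$ with zero diagonal. Choose also a set $I$ of indices which contains exactly one third of each block.

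Start from the twist $w_i=u_i$. For each $i\in I$ in turn, move $w_i$ from $u_i$ to $u_i\pi$ along a smooth path of unitaries. Multiplication on the right by a permutation matrix preserves unbiasedness, so only the index which is moving can be exceptional. We obtain a path of twists $w^{(k)}(t)$, for $t\in\mathbb R$, and a number $c_k>0$ such that:
\begin{itemize}
\item $\|w^{(k)}(t)-w^{(k)}(s)\|\le|t-s|$;
\item for $t\le0$ we have $w_i=u_i$ for all $i$;
\item for $t\ge c_k$ we have $w_i=u_i\pi$ if $i\in I$, and $w_i=u_i$ otherwise.
\end{itemize}
For $\bt=(t_k)\in\RN$, let $M^\bt$ be the algebra of the ray with twists $w^{(k)}(t_k)$. We write $\bt\sim\bs$ if some isomorphism $M^\bt\to M^\bs$ carries $A$ onto $A$. By Proposition \ref{prop:nosym}, any such isomorphism is the identity on $A$.

\subsection{Some lemmas}

\begin{lemma}\label{lem:summable}
Let $v_k=w^{(k)}(s_k)^*\,w^{(k)}(t_k)\in L_k$, and let $\gamma_k=v_1\cdots v_k\in M^\bs$, with $\gamma_0=1$. There is an isomorphism $\theta:M^\bt\to M^\bs$ which is equal to $\Ad\gamma_k$ on $V_k$ for every $k\ge0$. If $\sum_k|t_k-s_k|<\infty$, then $\bt\sim\bs$.
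\begin{proof}
Suppose that $\theta$ has been defined as an isomorphism $M_k^\bt\to M_k^\bs$. Since $\gamma_{k-1}\in M_k^\bs$, the map $\Ad\gamma_{k-1}^*\circ\theta$ is another such isomorphism, and it is the identity on $K_k\subseteq V_{k-1}$. The automorphism $\Ad v_k$ of $V_k$ carries the embedding (\ref{eq:twist}) for $t_k$ to the embedding for $s_k$. These two maps combine into an isomorphism $M_{k+1}^\bt\to M_{k+1}^\bs$ of amalgamated free products. Composing it with $\Ad\gamma_{k-1}$ gives the required extension of $\theta$.

If the sum is finite, then $\gamma_k$ converges in norm to a unitary $\gamma$. For $a\in A_l$ we have $\theta(a)=\gamma_ka\gamma_k^*$ for all $k\ge l$. Hence $\Ad\gamma^*\circ\theta$ is the identity on $A$.
\end{proof}
\end{lemma}

Taking $\bs=0$, we identify every $M^\bt$ with the single algebra $M=M^0\cong\fA_\infty$. This identification is the identity on $K_1$, and it restricts to an embedding $\iota^\bt:A\to M$. For $a\in A_l$ the map $\bt\mapsto\iota^\bt(a)$ is continuous. Since every $\iota^\bt$ is isometric for $\|\cdot\|_2$, the same is true for all $a\in A$. By definition, $\bt\sim\bs$ if and only if the maximal amenable subalgebras $\iota^\bt(A)$ and $\iota^\bs(A)$ are conjugate.

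\begin{lemma}\label{lem:far}
Suppose that $t_i=t_i'$ for all $i<k$, while $t_k\le0$ and $t'_k\ge c_k$. Let $\theta:M^\bt\to M^{\bt'}$ be an isomorphism which is the identity on $A$. Then $\|\theta(u)-u\|_2>1/3$ for some unitary $u\in K_1$.
\begin{proof}
Suppose not. Let $M^\bt$ act on the left of $\cH=L^2(M^{\bt'})$ through $\theta$, let $M^{\bt'}$ act on the right, and let $\xi=1$. Since $M_k^\bt=M_k^{\bt'}$, the space $\cH$ is a bimodule over this common algebra, which contains $L_1,\ldots,L_{k-1}$ and $K_k$. The vector $\xi$ is $A$-central, and:
\[ \|P_{K_1}\xi\|\ge\int\operatorname{Re}\tau(\theta(u)u^*)\,du\ge1-\frac1{18}. \]
If $k\ge2$, we apply Lemmas \ref{lem:gap} and \ref{lem:transmit} at the levels $1,\ldots,k-1$, and use $P_{L_{k-1}}\le P_{K_k}$. For every $k\ge1$ we thus have:
\begin{equation}\label{eq:large}
\|P_{K_k}\xi\|\ge1-\frac1{18}-\Lambda_1=\frac89 .
\end{equation}

The space $\cH$ is also a bimodule over $L_k$. Here $K_k$ acts on the left through the twist $w=w^{(k)}(t_k)$, and on the right through $w'=w^{(k)}(t_k')$. We claim that:
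\[ \|P_{A_{k+1}}P_{K_k}\|^2\le\frac23 . \]
Since $P_{A_{k+1}}\xi=\xi$ and $(8/9)^2>2/3$, this will contradict equation (\ref{eq:large}).

As in Lemma \ref{lem:gap}, it is enough to prove the claim in $L^2(\Mat_a\otimes\Mat_{b_k})$, for a single block of size $a$. The $K_k$-central vectors are those of the form:
\[ X=w^*(1\otimes x)w',\qquad\|X\|=\|x\|_2,\qquad\|P_{A_{k+1}}X\|^2=\frac1a\sum_i\|E_\Delta(w_i^*xw_i')\|_2^2 . \]
Put $x^\circ=x-\tau(x)$. For $i\notin I$, the $i$th term of the sum is $|\tau(x)|^2+\|E_{u_i\Delta u_i^*}(x^\circ)\|_2^2$. By orthogonality, the second parts of these terms add up to at most $\|x^\circ\|_2^2$. For $i\in I$, the $i$th term is at most $\|x^\circ\|_2^2$, because $E_\Delta(\pi)=0$. Therefore:
\[ \|P_{A_{k+1}}X\|^2\le\frac23|\tau(x)|^2+\Bigl(\frac1a+\frac13\Bigr)\|x^\circ\|_2^2\le\frac23\|x\|_2^2 . \qedhere \]
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:meager}
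Every class of $\sim$ is meager in $\RN$, and contains only countably many points of $\prod_k\{0,c_k\}$.
\begin{proof}
Fix $\bs$. The embeddings $K_1\to M$ form a separable space for the metric $\sup_u\|\rho(u)-\rho'(u)\|_2$, where $u$ runs over the unitaries of $K_1$. Cover this space by open sets $\mathcal U_1,\mathcal U_2,\ldots$ of diameter at most $1/3$. By Proposition \ref{prop:nosym}, the class of $\bs$ is the union of the sets:
\[ \mathcal C_l=\{\bt \;:\; \theta\circ\iota^\bt=\iota^\bs\text{ and }\theta|_{K_1}\in\mathcal U_l\text{ for some }\theta\in\Aut(M)\}. \]
If $\bt,\bt'\in\mathcal C_l$, with automorphisms $\theta$ and $\theta'$, then $\theta'^{-1}\theta$ moves no unitary of $K_1$ by more than $1/3$. So no pair of points of $\mathcal C_l$ satisfies the hypothesis of Lemma \ref{lem:far}. In particular $\mathcal C_l$ contains at most one point of $\prod_k\{0,c_k\}$.

The group $\Aut(M)$ is Polish, and $\mathcal C_l$ is the projection of a Borel subset of $\RN\times\Aut(M)$. It is therefore analytic, and has the Baire property. Suppose that it is not meager. Then it is comeager in a non-empty open set $\mathcal O$ which, for some $k$, places no restriction on the $k$th coordinate. Adding $c_k+1$ to this coordinate is a homeomorphism $\bt\mapsto\bt'$ of $\mathcal O$. Hence there is a point $\bt\in\mathcal O$ with $-1<t_k<0$ such that both $\bt$ and $\bt'$ lie in $\mathcal C_l$. This pair satisfies the hypothesis of Lemma \ref{lem:far}, which is a contradiction.
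\end{proof}
\end{lemma}

\subsection{The proof}

The second assertion of Lemma \ref{lem:meager} gives continuum many conjugacy classes. There cannot be more, since every abelian subalgebra has a single generator.

For the rest we use Hjorth's theorem \cite[Chapter 3]{Hjo00}, in the following form. The action of $\ell^1$ on $\RN$ by translation is turbulent. Consequently, if a Borel map from $\RN$ to countable structures sends each coset of $\ell^1$ into one isomorphism class, then it sends a comeager set into one isomorphism class.

Suppose that $f$ is a map as in Theorem \ref{thm:class}, and let $y$ be a self-adjoint contraction which generates $A$. By Lemma \ref{lem:summable}, Hjorth's theorem applies to the map $\bt\mapsto f(\iota^\bt(y))$. Thus one class of $\sim$ is comeager. This contradicts Lemma \ref{lem:meager}, and Theorem \ref{thm:class} is proved.

\section{Proof of Theorem \ref{thm:fc}}\label{sec:general}

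For abelian $Q$, the theorem already follows from Theorem \ref{thm:rigid} and Proposition \ref{prop:tame}. To reach every $Q$, including the hyperfinite factor, we replace the unbiased unitaries by finite nilpotent groups.

\subsection{A ray of finite groups}

Let $q_k=2^{2^k}$, and let $\F$ be the field with $q_k$ elements. Consider the additive groups $X_k=\F^3$, $Y_k=\F^3$ and $U_k=\F$. Define:
\[ G_k=(X_k\oplus Y_k)\rtimes U_k,\qquad u\cdot(x,y)=(x,y+ux). \]
The subgroup $Y_k$ is central. Since $q_{k+1}=q_k^2$, we may fix a decomposition of additive groups:
\[ Y_k=C_k\oplus U_{k+1},\qquad|C_k|=q_k . \]
Thus $U_k\subseteq G_k\supseteq U_{k+1}$. In a unitary representation of a finite group $H$, we write $P_H$ for the projection onto the invariant vectors. The next lemma is a version of the familiar angle estimate for Heisenberg groups \cite{EJ10}.

\begin{lemma}\label{lem:heis}
If $\eta$ is an $X_k$-invariant vector in a unitary representation of $G_k$, then:
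\[ \|P_{U_k}\eta-P_{G_k}\eta\|\le q_k^{-1/2}\|\eta\| . \]
\begin{proof}
We may assume that $Y_k$ acts by a character $\chi$. If $\chi$ is trivial, then the actions of $X_k$ and $U_k$ commute, and $P_{U_k}\eta=P_{G_k}\eta$.

Otherwise $P_{G_k}=0$. For $u\in U_k$, the group $X_k$ acts on $u\eta$ by the character $x\mapsto\chi(-ux)$. These $q_k$ characters are distinct, so the vectors $u\eta$ are pairwise orthogonal. Their average has norm $q_k^{-1/2}\|\eta\|$.
\end{proof}
\end{lemma}

\subsection{The embedding}

By Connes' theorem \cite{Con76} and the type decomposition, $Q$ has a central projection $z\ne0$ for which one of the following holds:
\begin{itemize}
\item $Qz$ is the tensor product of an abelian algebra $Q^\circ$ with the hyperfinite $\mathrm{II}_1$ factor;
\item $Qz$ is the tensor product of a matrix algebra $Q^\circ$ with $L^\infty[0,1]$.
\end{itemize}
In the first case let $O_k$ be the algebra of all operators on $\ell^2(X_k\oplus C_k)$. In the second case let $O_k$ be the span of the translations on this space. In both cases $O_k$ contains the group $X_k\oplus C_k$, and:
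\[ Qz\cong Q^\circ\otimes O_1\otimes O_2\otimes\cdots \]
Choose increasing finite dimensional algebras $Q_k^\circ$ which generate $Q^\circ$, and $R_k$ which generate $Q(1-z)$. Write $O_{<k}=O_1\otimes\cdots\otimes O_{k-1}$, and define:
\begin{align*}
Q_k&=R_k\oplus(Q_k^\circ\otimes O_{<k}),\\
K_k&=R_k\oplus(Q_k^\circ\otimes O_{<k}\otimes\C[U_k]),\\
L_k&=R_{k+1}\oplus(Q_{k+1}^\circ\otimes O_{<k}\otimes B(\ell^2G_k)).
\end{align*}
The trace on $Q_k$ is that of $Q$, and the last tensor factors carry their canonical traces. We embed $K_k$ in $L_k$ by letting $U_k$ act on $\ell^2G_k$ by left translation.

Write each element of $G_k$ as a product $hu$, with $h\in X_k\oplus Y_k$ and $u\in U_k$. This gives:
\[ \ell^2G_k=\ell^2(X_k\oplus C_k)\otimes\ell^2(U_{k+1})\otimes\ell^2(U_k). \]
We embed $K_{k+1}$ in $L_k$ by letting $O_k\otimes\C[U_{k+1}]$ act on the first two factors. On the group $X_k\oplus C_k\oplus U_{k+1}$, this action agrees with left translation.

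We have defined a ray, with a thread $(Q_k)$ which generates a copy of $Q$ in $M\cong\fA_\infty$. Left translation by $u\in U_k$ is the tensor product of a permutation of $X_k\oplus Y_k$ with the shift by $u$ on $\ell^2(U_k)$. For $u\ne0$ this shift has trace zero, whereas $K_{k+1}$ acts trivially on $\ell^2(U_k)$. Hence $\delta_k=0$. By Proposition \ref{prop:maximal}, the algebra $Q$ is maximal amenable in $M$.

\subsection{There is no free complement}

Regard $G_k$ as a group of unitaries of $L_k$, by letting it act as the identity on the summand $R_{k+1}$ and by left translation on $\ell^2G_k$. Inside $M$, the copies of $U_{k+1}$ in $G_k$ and in $G_{k+1}$ coincide, and the groups $X_k$ and $C_k$ lie in $Q$.

Suppose that $Q\subseteq M\subseteq Q*N$. The algebras:
\[ B_r=Q(1-z)\oplus\bigl(Q^\circ\otimes O_{<r}\otimes\C[X_r]\otimes\C[X_{r+1}]\otimes\cdots\bigr) \]
increase to $Q$. Thus the maps $\Phi_r=E_M\circ E_{B_r*N}$ form a deformation of $M$, and by (F1) they restrict to $E_{B_r}$ on $Q$. Let $(\cH_r,\xi_r)$ be associated with $\Phi_r$, and let the groups $G_k$ act on $\cH_r$ by conjugation.

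Every $X_k$ lies in $B_r$, so $\xi_r$ is invariant under all of these groups by equation (\ref{eq:gns}). Lemmas \ref{lem:heis} and \ref{lem:transmit} give:
\[ \|P_{G_k}\xi_r\|\ge\|P_{U_j}\xi_r\|-\sum_{i\ge j}q_i^{-1/2}\qquad\text{for all } k\ge j . \]
On the other hand, if $k\ge r$, then $\Phi_r(c)=1-z$ for every non-trivial $c\in C_k$. Therefore:
\[ \|P_{G_k}\xi_r\|^2\le\|P_{C_k}\xi_r\|^2=\frac1{q_k}\sum_{c\in C_k}\tau(\Phi_r(c)c^*)=1-\Bigl(1-\frac1{q_k}\Bigr)\tau(z)\le1-\frac{\tau(z)}2 . \]
Taking $k$ large, we find that for all $j$ and $r$:
\[ \|P_{U_j}\xi_r\|\le\Bigl(1-\frac{\tau(z)}2\Bigr)^{1/2}+\sum_{i\ge j}q_i^{-1/2}. \]
Fix $j$ so large that the right hand side is less than $1$. Since $U_j$ is finite and $(\Phi_r)$ is a deformation, the left hand side tends to $1$ as $r\to\infty$. This contradiction proves Theorem \ref{thm:fc}.

\section{Conclusion}

We have shown that maximal amenability does not characterize the subalgebra generated by one variable of a semicircular system. The free complementation problem has a negative answer for every isomorphism type of subalgebra, and in the abelian case the counterexamples cannot be classified by countable structures.

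Our examples have no free complement, but they are intersections of the algebras $T_k$, each of which splits off from $\fA_n$ over a finite dimensional subalgebra. Is every maximal amenable subalgebra of $\fA_n$ an intersection of this kind?

A freely complemented diffuse abelian subalgebra $A$ is maximal amenable, and all of its projections belong to $\mathcal R(A\subseteq\fA_n)$. Do these two conditions together imply the existence of a free complement? If not, is it enough to ask that every trace preserving automorphism of a maximal amenable abelian subalgebra extend to $\fA_n$?

\end{document}
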